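\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\CC{{\mathbb C}}
\newcommand\PP{{\mathbb P}}
\newcommand\OO{{\mathcal O}}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\Tor{Tor}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\ind{ind}
\DeclareMathOperator\res{res}

\title{The Green--Lazarsfeld index of general curves in $\mathbb{P}^r$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to an absolute constant factor, for how many steps the resolution of the ideal of a general curve of degree $d$ and genus $g$ in $\PP^r$ is linear. The answer is $r^2/(2d-g)$, with no assumption on speciality or linear normality. For Brill--Noether number zero, this gives about a third of the range predicted by the Minimal Syzygy Conjecture. The proof degenerates the curve to a union of rational normal curves and lines. In the special case, the residue theorem reduces the problem to the vanishing of a Koszul module.
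\end{abstract}

\maketitle

{\small 2020 \textit{Mathematics Subject Classification}. 14H51, 13D02, 14D06}

\section{Introduction}

Let $C\subset\PP^r$ be a nondegenerate smooth complex curve of degree $d$ and genus $g$, with homogeneous ideal $I_C\subset S=\CC[x_0,\dots,x_r]$. In the terminology of \cite{EGHP}, the curve has \emph{property $N_{2,p}$} if
\begin{equation}\label{eq:N2p}
\Tor_i^S(S/I_C,\CC)_{i+q}=0\qquad\text{for } 1\le i\le p \text{ and } q\ge 2 .
\end{equation}
This says that $I_C$ is generated by quadrics and that the first $p$ steps of its resolution are linear. For projectively normal curves it is the property $N_p$ of Green and Lazarsfeld. The \emph{Green--Lazarsfeld index} $\ind(C)$ is the largest $p$ with $0\le p\le r$ for which \eqref{eq:N2p} holds. We study this number when $C$ is general in the sense of Brill--Noether theory.

The Hilbert function of a general curve is given by Larson's Maximal Rank Theorem \cite{Lar}. Its syzygies are understood only in certain ranges. Green \cite{Gre} proved $N_p$ for linearly normal curves of degree $d\ge 2g+1+p$. Voisin \cite{Voi02,Voi05} computed the index of a general canonical curve, and Farkas and Kemeny \cite{FK} treated general nonspecial line bundles in the range of the secant conjecture. In these results the degree is at most linear in $r$. The closest predecessor of our work is due to Ballico \cite{Bal}: a general nonspecial linearly normal curve has $N_p$ if, roughly, $g\le r^2/(2p+2)$.

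Two classes of curves lie outside these theorems. The first consists of the curves that are not linearly normal. For them there are results on projections from few points, see \cite{Par,AK}. The second consists of the curves whose speciality $s=g-d+r$ is at least two. The extreme case is that of Brill--Noether number zero, where $g=s(r+1)$ and $d=r(s+1)$. Here the Minimal Syzygy Conjecture \cite{Far,AF}, which arose in the construction of divisors of small slope on $\overline{\mathcal M}_g$, predicts $N_p$ when
\[(p+2)(s+1)=r+2 .\]
The case $s=1$ is Voisin's theorem. The case $p=0$ is proved in \cite{Far}, where computer verifications for $s=2$ and $p=1,2$ are also reported.

We find the order of magnitude of the index for all $d$, $g$ and $r$.

\begin{theorem}\label{thm:main}
Let $C\subset\PP^r$, $r\ge 3$, be a general curve of degree $d$ and genus $g$. Then $C$ has property $N_{2,p}$ whenever
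\[3(p+1)(2d-g)\le r(r+1).\]
Moreover,
\[\frac{r(r+1)}{3(2d-g)}-2\;<\;\ind(C)\;\le\;\frac{4(r+1)(r+2)}{2d-g}.\]
\end{theorem}

The upper bound comes from a known dimension count, and the content of the theorem is the lower bound. We do not obtain the optimal constant, so the Minimal Syzygy Conjecture itself is not proved here.

The main difficulty lies with special curves. Let $M=\Omega_{\PP^r}(1)$. For a nonspecial linearly normal curve, $N_p$ follows from the vanishing of the groups $H^1(C,\bigwedge^{i}M(1))$ with $i\le p+1$, and on a reducible curve one can try to check this one component at a time. For a special curve these groups are nonzero, and their exact dimensions are needed. We compute them on a union of $s+1$ rational normal curves and some chords. The rational normal curves are parametrized so that the pullbacks of $M$ have a large common subbundle. The residue theorem then separates the problem into $s$ statements, each about a single rational normal curve. These follow from the vanishing theorem for Koszul modules of Aprodu, Farkas, Papadima, Raicu and Weyman \cite{AFPRW}.

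Section \ref{sec:prelim} fixes notation and recalls the results that we use. In Section \ref{sec:chords} we construct the rational normal curves and prove the statement needed on each of them. Special curves are treated in Section \ref{sec:special}. Section \ref{sec:nonspecial} extends a bound of Ballico's type to nonspecial curves that need not be linearly normal. In Section \ref{sec:index} we derive the upper bound, finish the proof of Theorem \ref{thm:main}, and compare the two bounds.

\section{Preliminaries on syzygies of curves}\label{sec:prelim}

We work over $\CC$. We write $V=H^0(\PP^r,\OO(1))$ and $M=\ker(V\otimes\OO\to\OO(1))$. The fiber of $M$ at a point is the space of linear forms vanishing there. On a scheme mapping to $\PP^r$, the pullbacks of $M$ and $\OO(1)$ are denoted by $M$ and $L$. On a rational normal curve of degree $e\le r$ we have
\begin{equation}\label{eq:split}
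M\cong\OO(-1)^{e}\oplus\OO^{\,r-e}.
\end{equation}

\subsection{General curves}
Suppose that $r\ge3$ and that the Brill--Noether number $\rho=g-(r+1)(g-d+r)$ is nonnegative. Exactly one component of the space of nondegenerate maps of degree $d$ from smooth curves of genus $g$ to $\PP^r$ dominates the moduli of curves. Its general member is an embedding, which we call a \textbf{general curve}. See \cite{Vog} for a survey. The next theorem is used only for the upper bound.

\begin{theorem}[\cite{Lar}, see also \cite{JP}]\label{thm:mrc}
For a general curve $C\subset\PP^r$, the map $\Sym^2V\to H^0(C,L^2)$ is injective or surjective.
\end{theorem}

\subsection{Koszul maps}
Let $Y$ be a projective scheme with a map to $\PP^r$. For $i\ge1$, the exact sequence
\begin{equation}\label{eq:koszul}
0\to\textstyle\bigwedge^iM\otimes L\to\bigwedge^iV\otimes L\to\bigwedge^{i-1}M\otimes L^2\to0
\end{equation}
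gives a linear map
\[\mu_i(Y):\textstyle\bigwedge^iV\otimes V\to H^0(Y,\bigwedge^{i-1}M\otimes L^2).\]

\begin{definition}
We call $Y$ \emph{$k$-good} if $\mu_1(Y),\dots,\mu_k(Y)$ are surjective.
\end{definition}

The following criterion is standard. We include the proof because we do not assume linear normality.

\begin{lemma}\label{lem:criterion}
Let $f:X\to\PP^r$ be a nondegenerate map of degree $d$ from a connected nodal curve of genus $g$. Suppose that $X$ is $k$-good and that
\begin{equation}\label{eq:vanish}
H^1(X,f^*T_{\PP^r})=0,\qquad H^1(X,\textstyle\bigwedge^iM\otimes L^2)=0\quad\text{for }0\le i\le k.
\end{equation}
Then a general curve of degree $d$ and genus $g$ in $\PP^r$ has property $N_{2,k-1}$. If it is linearly normal, it has property $N_{k-1}$.
\end{lemma}

\begin{proof}
By the first vanishing, the forgetful morphism from the stack of maps to the stack of nodal curves is smooth at $f$. Hence $f$ is a limit of general curves. The second vanishing is an open condition. Where it holds, the targets of the maps $\mu_i$ form vector bundles, so being $k$-good is open as well. Thus the hypotheses hold for a general curve $C$.

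Since $L$ has a nonzero section, $H^1(C,\bigwedge^iM\otimes L^q)=0$ for all $i\le k$ and $q\ge2$. The case $i=1$ and the surjectivity of $\mu_1$ give $(S/I_C)_q=H^0(C,L^q)$ for $q\ge2$. The Koszul complex then identifies $\Tor_i^S(S/I_C,\CC)_{i+q}$, for $q\ge2$, with the cokernel of
\[\textstyle\bigwedge^{i+1}V\otimes(S/I_C)_{q-1}\to H^0(C,\bigwedge^iM\otimes L^q).\]
Let $i\le k-1$. For $q=2$ this map is $\mu_{i+1}$. For $q\ge3$ its cokernel embeds in $H^1(C,\bigwedge^{i+1}M\otimes L^{q-1})=0$.
\end{proof}

\subsection{Koszul modules}
Let $U$ be a vector space and let $K\subseteq\bigwedge^2U$ be a subspace. The \textbf{Koszul module} of $(U,K)$ is, in degree $q$, the middle homology of
\begin{equation}\label{eq:module}
K\otimes\Sym^qU\xrightarrow{\ \delta\ }U\otimes\Sym^{q+1}U\longrightarrow\Sym^{q+2}U .
\end{equation}
Here $\delta(u\wedge v\otimes H)=u\otimes vH-v\otimes uH$, and the second map is multiplication.

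\begin{theorem}[{\cite[Theorem 1.3]{AFPRW}}]\label{thm:afprw}
Let $\dim U\ge3$. Suppose that no nonzero element $\alpha\wedge\beta$ with $\alpha,\beta\in U^\vee$ vanishes on $K$. Then \eqref{eq:module} is exact in the middle for all $q\ge\dim U-3$.
\end{theorem}

If $\dim U=2$, the hypothesis means that $K=\bigwedge^2U$, and \eqref{eq:module} is exact for all $q\ge0$.

\section{Chords of rational normal curves}\label{sec:chords}

Let $P_e$ be the space of polynomials of degree at most $e$ in a variable $z$. In this section and the next we take $V=P_r$. We use the coordinate $t$ on $\CC\subset\PP^1$ and trivialize $\OO(e)$ over $\CC$ in the usual way. The standard rational normal curve $\gamma_0:\PP^1\to\PP^r$ sends $t$ to the functional $\varphi\mapsto\varphi(t)$. We have $\gamma_0^*M=P_{r-1}\otimes\OO(-1)$, with fiber $(z-t)P_{r-1}\subset V$ at $t$.

We call a section of $\bigwedge^iM^\vee$ \emph{constant} if it is the image of an element of $\bigwedge^iV^\vee$. The next lemma shows that constancy can be tested on finitely many chords, even when a part of each fiber is ignored. Its proof uses Hermite reciprocity in the form given in \cite{AFPRW}.

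\begin{lemma}\label{lem:chords}
Let $1\le i\le r/2$ and $m\ge3i-1$. Let $b_1,\dots,b_m\in\CC$ be distinct, and let $E_1,\dots,E_m\subseteq P_{r-2}^\vee$ be subspaces whose sum is direct. Let $\eta\in H^0(\PP^1,\gamma_0^*\bigwedge^iM^\vee)$. Suppose that, for every $l$, the functionals $\eta(b_l)$ and $\eta(b_l+1)$ agree on
\[\textstyle\bigwedge^i\big((z-b_l)(z-b_l-1)E_l^\perp\big).\]
Then $\eta$ is constant.
\end{lemma}

\begin{proof}
Let $U$ be the span of $1$ and the elementary symmetric polynomials in $z_1,\dots,z_i$, so that $\dim U=i+1$. The space $\Sym^eU$ is the space of symmetric polynomials of degree at most $e$ in each variable. Division by the Vandermonde determinant identifies $\bigwedge^iP_{e+i-1}$ with $\Sym^eU$. Under these identifications, multiplying each factor of a wedge product by $z-t$ becomes multiplication by
\[\lambda(t)=(z_1-t)\cdots(z_i-t)\in U.\]
Put $q=r-1-i$. Then $\bigwedge^iP_{r-2}=\Sym^qU$ and $\bigwedge^iV=\Sym^{q+2}U$.

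For $H\in\Sym^{q+1}U$, the function $t\mapsto\eta(t)(\lambda(t)H)$ is a polynomial of degree at most $i$. The coefficients of $\lambda(t)$ form a basis of $U$. So there is a functional $\varepsilon$ on $U\otimes\Sym^{q+1}U$ with
\[\eta(t)(\lambda(t)H)=\varepsilon(\lambda(t)\otimes H).\]
For $H\in\Sym^qU$, set
\begin{align*}
\Delta_H(t)&=\eta(t)\big(\lambda(t)\lambda(t+1)H\big)-\eta(t+1)\big(\lambda(t)\lambda(t+1)H\big)\\
&=\varepsilon\,\delta\big(\lambda(t)\wedge\lambda(t+1)\otimes H\big).
\end{align*}
The polynomial $\lambda(t)\wedge\lambda(u)$ has bidegree at most $(i,i)$ and is divisible by $u-t$. Hence $\deg\Delta_H\le2i-2$.

Choose a basis of $P_{r-2}^\vee$ that contains a basis of each $E_l$. Each vector of the dual basis lies in all but at most one of the spaces $E_l^\perp$. If $H$ is a wedge product of $i$ such vectors, then $\Delta_H(b_l)=0$ for at least $m-i\ge2i-1$ values of $l$. Therefore $\Delta_H=0$ for these $H$, and so for all $H$.

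Let $K\subseteq\bigwedge^2U$ be the span of all $\lambda(t)\wedge\lambda(t+1)$. We have shown that $\varepsilon$ vanishes on $\delta(K\otimes\Sym^qU)$. Identify $\alpha\in U^\vee$ with the polynomial $\alpha(t)=\alpha(\lambda(t))$. If $\alpha\wedge\beta$ vanishes on $K$ and $\beta\neq0$, then $\alpha(t)\beta(t+1)=\alpha(t+1)\beta(t)$. The rational function $\alpha/\beta$ is then periodic, hence constant, and $\alpha\wedge\beta=0$. Since $q\ge i-1$, Theorem \ref{thm:afprw} and the sentence after it show that $\varepsilon$ factors through $\Sym^{q+2}U=\bigwedge^iV$. This means that $\eta$ is constant.
\end{proof}

\subsection{Curves with a common subbundle}
Fix integers $k,s\ge1$, put $n=3k$, and assume $sn\le r$. Choose $a_1,\dots,a_s\in\CC$ such that the sets
\[D_j=\{a_j,\,a_j+1,\,\dots,\,a_j+n-1\}\]
are disjoint, and let $D$ be their union. Let $D_j^\circ$ be $D_j$ without its last element. We put $b^+=b+1$ for $b\in D_j^\circ$ and $(a_j+n-1)^+=a_j$. Let $h_j=\prod_{b\in D_j}(z-b)$.

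Choose also monic polynomials $f_j$ of degree $r+2-n$, where $f_j$ has no zero on $D_j$. The admissible data $(a_j,f_j)_{j=1}^s$ form an open subset of an affine space. For $b\in D_j$, let $w_b=1/(f_j(b)h_j'(b))$. We define linear maps $A_j:V\to P_{n-2}$ and $T_j:V\to P_r$ by
\[A_j\varphi=h_j(z)\sum_{b\in D_j}w_b\,\varphi(b)\Big(\frac1{z-b^+}-\frac1{z-b}\Big),\qquad T_j\varphi=\varphi+f_j\,A_j\varphi .\]
Evaluation gives
\begin{equation}\label{eq:nodes}
(T_j\varphi)(t)=\varphi(t)\ \text{ if }f_j(t)=0,\qquad w_{b^+}(T_j\varphi)(b^+)=w_b\,\varphi(b)\ \text{ if }b\in D_j .
\end{equation}
In other words, $T_j$ permutes cyclically the residues of $\varphi\,dz/(f_jh_j)$ along $D_j$.

If $T_j\varphi=0$, then $\varphi$ is divisible by $f_j$ and vanishes on $D_j$. As $\deg(f_jh_j)=r+2$, this forces $\varphi=0$. So $T_j$ is an isomorphism, and it defines a rational normal curve
\[\gamma_j:\PP^1\to\PP^r,\qquad t\mapsto\big(\varphi\mapsto(T_j\varphi)(t)\big).\]
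By \eqref{eq:nodes}, we have $\gamma_j(t)=\gamma_0(t)$ at the zeros of $f_j$, and $\gamma_j(b^+)=\gamma_0(b)$ for $b\in D_j$.

\begin{lemma}\label{lem:G}
There is a subbundle $G\subset V\otimes\OO_{\PP^1}$ whose fiber at $t\in\CC$ is
\[G_t=\{\varphi\in V:\ \varphi(t)=(A_1\varphi)(t)=\dots=(A_s\varphi)(t)=0\}.\]
It is contained in $\gamma_j^*M$ for $j=0,\dots,s$, and
\[G\cong\OO(-1)^{r-sn}\oplus\OO(-2)^{s(n-1)}.\]
\end{lemma}

\begin{proof}
For $\psi\in P_{r-1}$, direct substitution gives
\begin{equation}\label{eq:B}
\big(A_j((z-t)\psi)\big)(t)=(B_j\psi)(t),\qquad B_j\psi=\sum_{b\in D_j}w_b\,(b-b^+)\,\psi(b)\,\frac{h_j(z)}{z-b^+}.
\end{equation}
The polynomials $h_j/(z-b^+)$ form a basis of $P_{n-1}$. Since $sn\le r$, the values of $\psi$ on $D$ can be prescribed freely. Hence $(B_1,\dots,B_s):P_{r-1}\to P_{n-1}^{\,s}$ is surjective. The induced map $P_{r-1}\otimes\OO\to\OO(n-1)^s$ is then surjective, with kernel $\OO^{\,r-sn}\oplus\OO(-1)^{s(n-1)}$. Twisting this kernel by $\OO(-1)$ gives $G\subset\gamma_0^*M$. If $\varphi\in G_t$, then $(T_j\varphi)(t)=0$. So $G\subset\gamma_j^*M$ over $\CC$, and hence over $\PP^1$.
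\end{proof}

For $b\in D_j^\circ$, the forms in $G_b$ vanish at $\gamma_j(b)$ and at $\gamma_0(b)=\gamma_j(b+1)$. Thus $G_b$ lies in the fibers of $\gamma_j^*M$ at both $b$ and $b+1$.

\begin{proposition}\label{prop:constant}
Let the data $(a_j,f_j)$ be general, and let $1\le i\le k$ and $1\le j\le s$. Let $\eta\in H^0(\PP^1,\gamma_j^*\bigwedge^iM^\vee)$. If $\eta(b)$ and $\eta(b+1)$ agree on $\bigwedge^iG_b$ for all $b\in D_j^\circ$, then $\eta$ is constant.
\end{proposition}

\begin{proof}
For $b\in D_j^\circ$ and $l\in\{1,\dots,s\}\setminus\{j\}$, define a functional on $P_{r-2}$ by
\[\theta_{l,b}(\psi)=(A_l\varphi)(b),\qquad\text{where }\ T_j\varphi=(z-b)(z-b-1)\psi .\]
Let $E_b$ be the span of the $\theta_{l,b}$ with $l\ne j$. For $\varphi$ as in this formula, \eqref{eq:nodes} gives $\varphi(b)=0$. Then $(T_j\varphi)(b)=0$ and $f_j(b)\ne0$ give $(A_j\varphi)(b)=0$. It follows that
\[(z-b)(z-b-1)E_b^\perp\subseteq T_j(G_b).\]
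The isomorphism $T_j$ identifies $\gamma_j$ with the standard curve, and $|D_j^\circ|=3k-1$. By Lemma \ref{lem:chords}, it remains to show that the $(s-1)(n-1)$ functionals $\theta_{l,b}$ are linearly independent.

This is an open condition on the data, so one example suffices. Take $f_j$ divisible by all $h_l$ with $l\ne j$, which is possible because $sn\le r$. Then $\varphi$ and $T_j\varphi$ agree on $D_l$, so $A_l\varphi=A_lT_j\varphi$. By \eqref{eq:B},
\[\theta_{l,b}(\psi)=h_l(b)\sum_{u\in D_l}w_u\,(u^+-u)\,\psi(u)\,\tau_u(b),\qquad\tau_u(t)=\frac{t+1-u}{t-u^+}.\]
The evaluations at the points of $D\setminus D_j$ are independent on $P_{r-2}$. So it is enough that, for each $l\neq j$, the square matrix $(\tau_u(b))_{b\in D_j,\,u\in D_l}$ be invertible.

Since $n\ge3$, we have $u^+\ne u-1$, so $\tau_u$ has a pole at $u^+$. These poles are distinct, and hence the $\tau_u$ are linearly independent over $\CC$. By the Casoratian criterion, the determinant
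\[\det\big(\tau_u(t+m)\big)_{0\le m<n,\ u\in D_l}\]
vanishes identically only if the $\tau_u$ are dependent over the field of rational functions of period one. That field is $\CC$. So the matrix is invertible when $a_j-a_l$ is general.
\end{proof}

\section{Linear syzygies of special curves}\label{sec:special}

Throughout this section $s=g-d+r\ge1$ and $\rho\ge0$. Then
\[g=s(r+1)+\rho,\qquad d=r(s+1)+\rho .\]

\begin{theorem}\label{thm:special}
A general special curve of degree $d$ in $\PP^r$ has property $N_p$ whenever
\[(p+1)(3d+r)\le r(r+1).\]
\end{theorem}

Put $k=p+1$, $n=3k$ and $c=\lfloor4+3\rho/r\rfloor$. The hypothesis reads $k(3s+4+3\rho/r)\le r+1$. It implies
\begin{equation}\label{eq:budget}
sn+kc\le r+1 .
\end{equation}
In particular $sn\le r$, and Section \ref{sec:chords} applies. We fix general data $(a_j,f_j)$. The zeros of $f_1\cdots f_s$ are then simple and lie outside $D$. We also choose $\rho$ general pairs $(x_m,y_m)\in\CC^2$.

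\subsection{The nodal curve}
Take copies $R_0,\dots,R_s$ and $\ell_1,\dots,\ell_\rho$ of $\PP^1$, and glue them in the following way.
\begin{enumerate}
\item[$\circ$] For each zero $t$ of $f_j$, identify $t\in R_j$ with $t\in R_0$.
\item[$\circ$] For each $b\in D_j$, identify $b^+\in R_j$ with $b\in R_0$.
\item[$\circ$] Identify two points of $\ell_m$ with $x_m,y_m\in R_0$.
\end{enumerate}
The result is a connected nodal curve $X$ of genus $s(r+1)+\rho=g$. We map $R_j$ to $\PP^r$ by $\gamma_j$, and we map $\ell_m$ isomorphically onto the chord through $\gamma_0(x_m)$ and $\gamma_0(y_m)$. This gives a nondegenerate map $f:X\to\PP^r$ of degree $d$.

Attaching chords and $(r+2)$-secant rational normal curves is a classical way to reach general curves, see \cite{Ser}. What matters here is the special position of the curves $\gamma_j$.

The curve $X$ satisfies \eqref{eq:vanish}. Indeed, a vector bundle on $X$ has no $H^1$ if this is true on $R_0$, and on every other component after twisting down by its nodes. Each $R_j$ with $j\ge1$ has $r+2$ nodes, and each $\ell_m$ has two. By \eqref{eq:split}, the summands of $f^*T_{\PP^r}=M^\vee\otimes L$ have degree $r+1$ on $R_j$ and at least $1$ on $\ell_m$. For $i\le k$, those of $\bigwedge^iM\otimes L^2$ have degree $2r-i\ge r+1$ on $R_j$ and at least $1$ on $\ell_m$.

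Let $W_m\subset V$ be the space of polynomials vanishing at $x_m$ and $y_m$. Let $G'\subseteq G$ and $M'\subseteq\gamma_0^*M$ be the subsheaves of sections whose values at $x_m$ and at $y_m$ lie in $W_m$, for all $m$.

\begin{lemma}\label{lem:balanced}
The bundles $G'$ and $M'$ are sums of line bundles of degree at least $-c$. Consequently, for $1\le i\le k$,
\[H^1\big(\PP^1,(\textstyle\bigwedge^iG')(r-sn)\big)=0,\qquad H^1\big(\PP^1,(\bigwedge^iM')(r)\big)=0 .\]
\end{lemma}

\begin{proof}
Let $N_0$ be $G$ or $\gamma_0^*M$, and let $N_m\subseteq N_0$ be the subsheaf defined by the first $m$ pairs. We first check that $\chi(N_0(c-2))\ge2\rho$. We have $c-2\ge1+3\rho/r$. For $\gamma_0^*M$ the Euler characteristic is $(c-2)r$, which is at least $2\rho$. For $G$, Lemma \ref{lem:G} and the inequalities $3s\le sn\le r$ give
\[\chi(G(c-2))=(c-2)(r-s)-s(n-1)\ge(r-sn)+\frac{3\rho(r-s)}r\ge2\rho .\]

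We now prove $H^1(N_m(c-1))=0$ by induction on $m$. For $m=0$ this follows from the splitting types. Let $m<\rho$. Then $\chi(N_m(c-2))\ge2\rho-2m>0$, so $N_m(c-2)$ has a nonzero section. We view it as a polynomial $\sigma(t,z)$. Both $\sigma$ and $t\sigma$ are sections of $N_m(c-1)$. For a general pair $(x,y)$, the matrix of their values at $(t,z)=(x,y)$ and $(t,z)=(y,x)$ has determinant
\[(y-x)\,\sigma(x,y)\,\sigma(y,x)\ne0 .\]
So the next pair imposes two independent conditions on $H^0(N_m(c-1))$, and $H^1(N_{m+1}(c-1))=0$. This proves the first assertion. The second follows because $r-sn-ic\ge-1$ by \eqref{eq:budget}.
\end{proof}

\subsection{The residue computation}

\begin{proposition}\label{prop:h1}
For $1\le i\le k$ we have $h^1(X,\bigwedge^iM\otimes L)\le s\binom{r+1}{i}$.
\end{proposition}

\begin{proof}
Put $F=\bigwedge^iM\otimes L$. By Serre duality we must bound the dimension of $\Hom(F,\omega_X)$. Let $\xi$ be an element of this space. For each component $Y$ and each node $y\in Y$, the residue of $\xi|_Y$ is a functional $\res_{Y,y}$ on the fiber $F_y$. The two branches at a node give opposite functionals. The residue theorem says that
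\begin{equation}\label{eq:residue}
\sum_{y}\res_{Y,y}(\sigma(y))=0\qquad\text{for all }\sigma\in H^0(Y,F).
\end{equation}

On $\ell_m$, the bundle $F$ contains $\bigwedge^iW_m\otimes\OO(1)$. Sections of this subbundle take arbitrary values at the two nodes. By \eqref{eq:residue}, the residues at both nodes of $\ell_m$ vanish on $\bigwedge^iW_m\otimes L$.

On $R_j$ with $j\ge1$, the sections of $\omega_X|_{R_j}$ are the differentials $\varphi(t)\,dt/(f_jh_j)$ with $\varphi\in P_r$. So we can write
\[\xi|_{R_j}=\eta_j\,\frac{dt}{f_j(t)h_j(t)},\qquad\eta_j\in H^0(\PP^1,\gamma_j^*\textstyle\bigwedge^iM^\vee).\]
Here $L|_{R_j}=\OO(r)$ is trivialized through $T_j$. For $b\in D_j$ we get $\res_{R_j,b}=w_b\,\eta_j(b)$.

We claim that each $\eta_j$ is constant. Fix $b\in D_j^\circ$ and $v\in\bigwedge^iG_b$. By Lemma \ref{lem:balanced}, there is a section $\sigma$ of $(\bigwedge^iG')(r)$ with $\sigma(b)=v$ that vanishes at the other points of $D$. By Lemma \ref{lem:G}, it defines a section of $F$ on each of $R_0,\dots,R_s$. Add the identities \eqref{eq:residue} for these $s+1$ components.

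The points $x_m$ and $y_m$ contribute nothing, because the values of $\sigma$ there lie in $\bigwedge^iW_m\otimes L$. At a zero of $f_l$, the trivializations of $L$ on $R_0$ and on $R_l$ agree by \eqref{eq:nodes}, so the contributions of the two branches cancel. All other terms come from points of $D$. We are left with
\[\res_{R_j,b}(v)+\res_{R_0,b}(v)=0 .\]
The point $b\in R_0$ is glued to $b+1\in R_j$. By \eqref{eq:nodes}, the vector $1$ of $L$ in the trivialization on $R_0$ equals $w_b/w_{b+1}$ in the trivialization on $R_j$. Hence
\[\res_{R_0,b}(v)=-\frac{w_b}{w_{b+1}}\,w_{b+1}\,\eta_j(b+1)(v).\]
We obtain $\eta_j(b)(v)=\eta_j(b+1)(v)$, and the claim follows from Proposition \ref{prop:constant}.

The map $\xi\mapsto(\eta_1,\dots,\eta_s)$ therefore has rank at most $s\binom{r+1}i$. It remains to see that it is injective. If all $\eta_j$ vanish, then $\xi|_{R_0}$ has poles only at the points $x_m$ and $y_m$, with residues vanishing on $\bigwedge^iW_m\otimes L$. So it restricts to a regular homomorphism $(\bigwedge^iM')(r)\to\omega_{\PP^1}$. This homomorphism is zero by Lemma \ref{lem:balanced} and Serre duality. As $M'$ has full rank in $\gamma_0^*M$, we get $\xi|_{R_0}=0$. Then $\xi|_{\ell_m}$ has no poles. It vanishes because the summands of $F|_{\ell_m}$ have nonnegative degree.
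\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:special}]
Let $1\le i\le k$. By \eqref{eq:koszul} and \eqref{eq:vanish}, the map
\[H^1(X,\textstyle\bigwedge^iM\otimes L)\to\bigwedge^iV\otimes H^1(X,L)\]
is surjective. We have $h^0(X,L)\ge r+1$ and $\chi(X,L)=r+1-s$, so $h^1(X,L)\ge s$. Proposition \ref{prop:h1} now shows that this map is an isomorphism and that $h^1(X,L)=s$. Thus $H^0(X,L)=V$, and the long exact sequence of \eqref{eq:koszul} shows that $\mu_i(X)$ is surjective. So $X$ is $k$-good. A general curve is linearly normal by semicontinuity, and Lemma \ref{lem:criterion} completes the proof.
\end{proof}

\section{Linear syzygies of nonspecial curves}\label{sec:nonspecial}

We turn to the range $d\ge g+r$. When $d=g+r$, a bound with the same leading term as the one below is due to Ballico \cite{Bal}. When $d>g+r$, the curve is not linearly normal.

\begin{theorem}\label{thm:nonspecial}
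A general curve of genus $g$ and degree $d\ge g+r$ in $\PP^r$ has property $N_{2,p}$ whenever
\[2(p+1)(2d-g)\le r^2 .\]
\end{theorem}

We attach rational normal curves while enlarging the ambient space, in the manner of the inductive constructions of Ballico and Ellia \cite{BE}. To lose linear normality, we attach auxiliary curves and then discard all but finitely many of their points. In this section all schemes are reduced subschemes of projective spaces.

A $k$-good scheme $Y\subset\PP^e$ stays $k$-good in any larger space $\PP^r\supset\PP^e$. To see this, write $V=V_0\oplus W$, where $W$ is the space of forms vanishing on $\PP^e$. On $Y$ we have $M=M_0\oplus(W\otimes\OO)$, where $M_0$ is the bundle of $\PP^e$. On $\bigwedge^aW\otimes\bigwedge^{i-a}V_0\otimes V_0$ with $a<i$, the map $\mu_i$ is, up to sign, the identity tensored with the map $\mu_{i-a}$ of $\PP^e$. These pieces cover the target.

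\begin{lemma}\label{lem:attach}
Let $Y\subset\PP^e$ be $k$-good, and let $Z\subseteq Y$ be a set of $e+1$ points spanning $\PP^e$. Let $r\ge e+k$, and let $A\subset\PP^r$ be a rational normal curve of degree $r$ through $Z$. Then $Y\cap A=Z$ as schemes, and $Y\cup A$ is $k$-good.
\end{lemma}

\begin{proof}
Every subscheme of $A$ of length $e+2$ spans a space of dimension $e+1$. So $A\cap\PP^e=Z$, and the ideal sheaf of $Y$ in $Y\cup A$ is $\OO_A(-Z)$. The space $W$ of linear forms vanishing on $\PP^e$ equals $H^0(A,L(-Z))$. Let $1\le i\le k$. Since $\mu_i(Y)$ is surjective, it suffices to show that $\bigwedge^iV\otimes W$ maps onto $H^0(A,\bigwedge^{i-1}M\otimes L^2(-Z))$. This follows from \eqref{eq:koszul}, because the summands of $\bigwedge^iM\otimes L(-Z)$ on $A$ have degree $r-e-1-i\ge-1$.
\end{proof}

\begin{lemma}\label{lem:discard}
Let $Y$ be a $k$-good nodal curve spanning $\PP^e$. Let $r\ge e+2k$ and $1\le j\le e+1$. There is a rational normal curve $A\subset\PP^r$ of degree $r$, meeting $Y$ in exactly $j$ points, such that $Y\cup A$ is nodal and $k$-good.
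\end{lemma}

\begin{proof}
Choose a set $Z$ of $e+1$ smooth points of $Y$ spanning $\PP^e$. Choose a rational normal curve $A'\subset\PP^{e+k}$ of degree $e+k$ through $Z$. By Lemma \ref{lem:attach}, $Y\cup A'$ is $k$-good.

Let $Z'$ consist of $j$ points of $Z$ and $e+k+1-j$ points of $A'\setminus Z$. The ideal sheaf of $Y\cup Z'$ in $Y\cup A'$ is $\OO_{A'}(-(Z\cup Z'))$, and $|Z\cup Z'|\le2e+k+1$. For $i\le k$, the summands of its tensor product with $\bigwedge^{i-1}M\otimes L^2$ have degree at least
\[2(e+k)-(k-1)-(2e+k+1)=0 .\]
So every section of $\bigwedge^{i-1}M\otimes L^2$ on $Y\cup Z'$ extends to $Y\cup A'$. Hence $Y\cup Z'$ is $k$-good.

The set $Z'$ spans $\PP^{e+k}$ and meets $Y$ in $j$ points. We conclude by applying Lemma \ref{lem:attach} to $Y\cup Z'$ and a rational normal curve $A\subset\PP^r$ through $Z'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonspecial}]
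Put $k=p+1$. A rational normal curve is $k$-good, by \eqref{eq:split} and \eqref{eq:koszul}. Call a triple $(d,g,r)$ \emph{attainable} if it arises from some $(e,0,e)$ with $e\ge1$ by a sequence of the moves
\begin{align}
(d,g,e)&\longmapsto(d+r,\ g+e,\ r) &&\text{with } r\ge e+k,\tag{I}\\
(d,g,e)&\longmapsto(d+r,\ g+a,\ r) &&\text{with } r\ge e+2k,\ 0\le a\le e.\tag{II}
\end{align}
By Lemmas \ref{lem:attach} and \ref{lem:discard}, an attainable triple is realized by a connected $k$-good nodal curve $X$ of degree $d$ and genus $g$ spanning $\PP^r$.

Each component of $X$ is a rational normal curve of some degree $e$ that meets the earlier components in at most $e+1$ points. On it, $L$ and all summands of $\bigwedge^iM\otimes L^2$ have degree at least $e$. So these bundles have no $H^1$ on $X$. By the Euler sequence, neither has $T_{\PP^r}|_X$. In view of Lemma \ref{lem:criterion}, it suffices to prove that $(d,g,r)$ is attainable whenever $r\ge 1$, $d\ge g+r$ and $2k(2d-g)\le r^2$.

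\emph{Rational curves.} We first show that $(d,0,r)$ is attainable if $d=r$, or if $d>r$ and $4kd\le r(r+2k)$. In the second case
\begin{equation}\label{eq:rational}
0<4k(d-r)\le r(r-2k).
\end{equation}
Put $e=\min(d-r,\,r-2k)\ge1$. Then either $d-r=e$, or $d-r>e$ and $4k(d-r)\le e(e+2k)$. By induction on $r$, the triple $(d-r,0,e)$ is attainable, and we apply (II) with $a=0$.

\emph{The range $g\le r-k$.} Here $4kd=2k(2d-g)+2kg\le r(r+2k)$. This settles $g=0$. If $g\ge1$, then $d>r$ and \eqref{eq:rational} holds. If $g\le r-2k$, the number $e$ above is at least $g$, and we apply (II) with $a=g$ to $(d-r,0,e)$. If $g>r-2k$, then $d-r\ge g$, and \eqref{eq:rational} gives $4k(d-r)\le g(g+2k)$. So $(d-r,0,g)$ is attainable, and we apply (I).

\emph{The range $g>r-k$.} Since $2d-g\ge2r$, we have $r\ge4k$. The triple $(d',g',r')=(d-r,\,g-r+k,\,r-k)$ satisfies $d'\ge g'+r'$ and
\[2k(2d'-g')\le r^2-2k(r+k)\le(r')^2 .\]
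It is attainable by induction on $r$, and (I) takes it to $(d,g,r)$.
\end{proof}

\section{The Green--Lazarsfeld index}\label{sec:index}

The upper bound rests on a comparison of ranks that appears, for $\rho=0$, in \cite[Section 2]{Far}.

\begin{lemma}\label{lem:upper}
If a general curve has property $N_{2,p}$ with $1\le p\le r$, then $d>g$ and
\begin{equation}\label{eq:count}
(p+2)\Big(2d-g+1-\frac{pd}r\Big)\le(r+1)(r+2).
\end{equation}
\end{lemma}

\begin{proof}
The curve lies on a quadric. By Theorem \ref{thm:mrc}, the map $\Sym^2V\to H^0(C,L^2)$ is surjective and not injective. If $s=g-d+r\ge1$, this gives
\[\binom{r+2}2>2d-g+1\ge s(r-1)+2r+1 .\]
So $s<r/2$ and $d-g=r-s>0$. If $s\le0$, then $d>g$ is clear.

Since $(S/I_C)_2=H^0(C,L^2)$, the cokernel of $\mu_{p+1}(C)$ is $\Tor_p^S(S/I_C,\CC)_{p+2}=0$. The kernel of $\mu_{p+1}(C)$ contains $\bigwedge^{p+2}V$, so its rank is at most
\[(r+1)\binom{r+1}{p+1}-\binom{r+1}{p+2}=\binom rp\frac{(r+1)(r+2)}{p+2}.\]
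By Riemann--Roch, its target has dimension at least $\binom rp(2d-g+1-pd/r)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $p\ge1$ and $3(p+1)(2d-g)\le r(r+1)$. If $d\ge g+r$, Theorem \ref{thm:nonspecial} applies because $2(r+1)\le3r$. Otherwise $s\ge1$ and $2d-g\ge s(r-1)$. The hypothesis gives $6s(r-1)\le r(r+1)$, so $s\le r/3$. Then
\[3d+r\le3(d+r-s)=3(2d-g),\]
and Theorem \ref{thm:special} applies. This proves the first assertion. The lower bound for $\ind(C)$ follows by taking the largest such $p$, which is less than $r$ because $2d-g\ge2r$. If there is no such $p$, the lower bound is negative.

For the upper bound we may assume $p=\ind(C)\ge1$. Put $p'=\max(1,\lfloor p/2\rfloor)$. Then $p'\le r/2$ and $p'+2\ge(p+2)/2$. By Lemma \ref{lem:upper} we have $d\le2d-g$, so $p'd/r\le(2d-g)/2$. Inequality \eqref{eq:count} for $p'$ now gives $(p+2)(2d-g)\le4(r+1)(r+2)$.
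\end{proof}

Table \ref{tab:compare} compares Theorems \ref{thm:special} and \ref{thm:nonspecial} with \eqref{eq:count} for three families. For example, a general curve of genus $2400$ and degree $2691$ in $\PP^{299}$ has $s=8$ and $\rho=0$. Its index lies between $9$ and $31$.

\begin{table}[h]
\begin{center}
\small
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|c|c|c|}
\hline
Curves & Sufficient & Necessary\\
\hline
$g=0$ & $4(p+1)d\le r^2$ & $(p+2)(2d+1-\frac{pd}{r})\le(r+1)(r+2)$\\
\hline
$d=g+r$ & $2(p+1)(d+r)\le r^2$ & $(p+2)d\le r(r+1)$\\
\hline
$\rho=0$, $s\ge1$ & $(p+1)(3s+4)\le r+1$ & $(p+2)(s+1)\le r+2$\\
\hline
\end{tabular}
\end{center}
\vspace{0.3cm}
\caption{Conditions for $N_{2,p}$ on a general curve, for $1\le p\le r-2$.}
\label{tab:compare}
\end{table}

\begin{remark}
Suppose that $(2d-g)/r$ and $r^2/(2d-g)$ both tend to infinity. Then $\ind(C)/r$ tends to zero by Theorem \ref{thm:main}, so the term $pd/r$ in \eqref{eq:count} is negligible. We obtain
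\[\Big(\frac13-o(1)\Big)\frac{r^2}{2d-g}\le\ind(C)\le\big(1+o(1)\big)\frac{r^2}{2d-g}.\]
For nonspecial curves, $\frac13$ can be replaced by $\frac12$. The factor three comes from Lemma \ref{lem:chords}: it needs $2k-1$ chords to determine the polynomials $\Delta_H$, and $k$ more to allow for the subspaces $E_l$. The Minimal Syzygy Conjecture suggests that the correct constant is one.
\end{remark}

\end{document}
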